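\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\calA}{\mathcal A}
\newcommand{\calE}{\mathcal E}
\newcommand{\calS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title{Sums of three cubes via large values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Wooley's theorem that $\gg X^{0.91709477}$ integers up to $X$ are sums of three positive cubes, and of the sixth moment estimate behind it. The main step is a single efficient difference, with a modulus chosen according to the size of the smooth Weyl sum. No machine computation is needed, and the argument yields the larger exponent $0.9269$.
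\end{abstract}
\maketitle

\section{Introduction}
Let $N(X)$ count the integers up to $X$ that are sums of three positive cubes. It is conjectured that $N(X)\gg X$. The strongest unconditional result of which we are aware is Wooley's bound $N(X)\gg X^{0.91709477}$ (see \cite[Theorem 1.1]{Woo2015}). Its proof combines two applications of the circle method to a differenced exponential sum with a numerical iteration between fractional moments. Our purpose is to give a simpler proof, in which the differenced sum is handled by a divisor estimate and Parseval's identity alone. The resulting bound is also stronger.

\begin{theorem}\label{thm1}
Put $\beta=(7+\sqrt{17})/12=0.92692\ldots$. Then $N(X)\gg X^{\beta-\eps}$ for each $\eps>0$. In particular, one has $N(X)\gg X^{0.91709477}$.
\end{theorem}

Apart from an $\eps$, the earlier exponents include $13/15$ and $47/54$, due to Davenport \cite{Dav1939,Dav1950}, and $8/9$, $19/21$ and $11/12$, due to Vaughan \cite{Vau1985,Vau1986,Vau1989}. Wooley passed $11/12$ by extending efficient differencing to fractional moments \cite{Woo1995}, and refined this method in \cite{Woo2000,Woo2015}. The exponent of \cite{Woo2015} is still the one that appears in recent work of Davidson \cite{Dvd2026}.

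As in Wooley's papers, the lower bound comes from a sixth moment. Let $\calA(P,R)$ be the set of positive integers up to $P$ having no prime factor larger than $R$. Write $e(z)=e^{2\pi iz}$, and put
\[
f(\alpha;P,R)=\sum_{x\in\calA(P,R)}e(\alpha x^3),\qquad
F(\alpha;P)=\sum_{1\le x\le P}e(\alpha x^3).
\]

\begin{theorem}\label{thm2}
Put $\delta=(5-\sqrt{17})/4=0.21922\ldots$. For each $\eps>0$ there is an $\eta>0$ such that, for $1\le R\le P^\eta$,
\[
\int_0^1|F(\alpha;P)^2f(\alpha;P,R)^4|\dd\alpha\ll P^{3+\delta+\eps}.
\]
\end{theorem}

This contains \cite[Theorem 1.2]{Woo2015}, where $0.24871567$ stands in place of $\delta+\eps$. On the way we show that square-root cancellation persists beyond the fifth moment. Throughout, we write
\begin{equation}\label{sigma}
\sigma=\tfrac12(1+\sqrt{17})=2.56155\ldots,\qquad\text{so that}\qquad
4/\sigma=\sigma-1\quad\text{and}\quad 2\delta=3-\sigma.
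\end{equation}

\begin{theorem}\label{thm3}
For each $\eps>0$ there is an $\eta>0$ such that, for $1\le R\le P^\eta$,
\[
\int_0^1|f(\alpha;P,R)|^{2\sigma}\dd\alpha\ll P^{\sigma+\eps}.
\]
\end{theorem}

Thus the fifth moment is $O(P^{5/2+\eps})$, whereas \cite[Theorem 1.5]{Woo2015} has the exponent $2.5878\ldots$. Moments beyond the sixth, which are also treated in \cite{Woo2015}, are not needed here and we do not consider them.

The idea can be outlined as follows, if we ignore common divisors and powers of $R$ and $P^\eps$. Let $m(P,K)$ be the measure of the set on which $|f(\alpha;P,R)|^2>KP$. Extracting a factor of size $M$ from each smooth number, and differencing once, leads to a bound of the shape
\[
m(P,K)\ll K^{-1}\bigl(m(P/M,K/M)+M^{-2}m(P/M,K/M)^{1/2}\bigr).
\]
With $M=K^{1/\sigma}$, the estimate $m(P,K)\ll K^{-\sigma}$ reproduces itself, by \eqref{sigma}. In \cite{Woo1995,Woo2000,Woo2015} one value of $M$ has to serve for an entire moment, and our gain comes from letting $M$ vary with $K$.

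The individual ingredients have a history. The factorisation of smooth numbers and the mean square of the differenced sum are due to Vaughan \cite{Vau1989}, who built on Davenport's use of congruences. From Wooley \cite{Woo1995} we take differencing against a weight that is not an even power, the separation of large common divisors, and the use of a maximal sum. The closest precedent for the strategy is the proof by Chow and Dietmann \cite{CD2026} that $G(k)\ll k$ in Waring's problem, developed further in \cite{Dvd2026}. They iterate on sets of large values and choose the size of the extracted factor adaptively. Their argument concerns large $k$ and values close to the trivial bound, and it rests on Weyl-type estimates for a Gram matrix. We use Vaughan's mean square instead, which is effective down to values of square-root size. The division into a diagonal term and an $L^2$ term on a level set also resembles the high-low method of Guth, Maldague and Wang \cite{GMW2024}.

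We carry out the differencing in \S2 and choose the weight in \S3. Theorem \ref{thm3} is proved in \S4, and Theorems \ref{thm2} and \ref{thm1} in \S5. The only arithmetic results that we quote are divisor bounds, the positive density of smooth numbers, and the textbook estimates for $F(\alpha;P)$ recalled in \S5.

Statements involving $\eps$ are asserted for every $\eps>0$, and the value of $\eps$ may change from line to line. Implicit constants depend at most on $\eps$, and from \S4 onwards also on $\eta$. In the proofs we suppose that $P$ is large and that $2\le R\le P$. All sets and functions are measurable, and $\|\cdot\|_p$ is the norm of $L^p[0,1]$. We often use the fact that the integral over $[0,1]$ of a function of period $1$ is unchanged when $\alpha$ is replaced by $d^3\alpha$, with $d\in\mathbb N$.

\section{A weighted mean value estimate}
In this section and the next, we suppose that $1\le Y\le P$ and $D\ge1$, and that $\calS$ is any set of integers in $[1,Y]$. Put
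\begin{equation}\label{gdef}
g(\alpha)=\sum_{x\in\calS}e(\alpha x^3)\qquad\text{and}\qquad
g_D(\alpha)=\max_{d\ge D}\biggl|\sum_{\substack{x\in\calS\\ d\mid x}}e(\alpha x^3)\biggr|.
\end{equation}

\begin{lemma}\label{diff}
Let $1\le M\le L\le P$, and let $W$ be a bounded non-negative function of period $1$. Suppose that
\begin{equation}\label{cover}
\sum_{M<m\le L}W(m^3\alpha)\ge1
\end{equation}
for all $\alpha$ in a set $\calE\subseteq[0,1)$. Then
\[
\int_\calE|g|^2\dd\alpha\ll P^\eps\Bigl(YL\|W\|_1+DYM^{-1}\|W\|_2+\int_\calE g_D^2\dd\alpha\Bigr).
\]
\end{lemma}

\begin{proof}
For $M<m\le L$ and $d\mid m$, let $g_{m,d}$ be the part of the sum $g$ in which $(x,m)=d$. By M\"obius inversion,
\[
g_{m,d}(\alpha)=\sum_{k\mid m/d}\mu(k)\sum_{\substack{x\in\calS\\ dk\mid x}}e(\alpha x^3),
\]
and so $g_{m,d}\ll P^\eps g_D$ when $d\ge D$. Hence, for every $m$, Cauchy's inequality gives
\[
|g(\alpha)|^2\ll P^\eps g_D(\alpha)^2+P^\eps\sum_{\substack{d\mid m\\ d<D}}|g_{m,d}(\alpha)|^2.
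\]
For each $\alpha\in\calE$ we use the $m$ that minimises the last sum. In view of \eqref{cover}, we obtain
\[
\int_\calE|g|^2\dd\alpha\ll P^\eps\int_\calE g_D^2\dd\alpha+P^\eps\sum_{d<D}J_d,
\]
where
\[
J_d=\sum_{\substack{M<m\le L\\ d\mid m}}\int_0^1|g_{m,d}(\alpha)|^2W(m^3\alpha)\dd\alpha.
\]
It therefore suffices to prove that
\begin{equation}\label{Jd}
J_d\ll P^\eps\bigl(d^{-2}YL\|W\|_1+YM^{-1}\|W\|_2\bigr).
\end{equation}

Write $m=dn$ and $x=dy$, and replace $d^3\alpha$ by $\alpha$. This gives
\begin{equation}\label{Jd2}
J_d=\sum_{M/d<n\le L/d}\int_0^1\biggl|\sum_{y\in\calS_n}e(\alpha y^3)\biggr|^2W(n^3\alpha)\dd\alpha,
\end{equation}
where $\calS_n$ is a set of integers in $[1,Y/d]$ coprime to $n$. A reduced residue modulo $n^3$ has at most $3^{\omega(n)}\ll P^\eps$ cube roots. Thus $\calS_n$ splits into $O(P^\eps)$ subsets, in each of which $y^3\equiv z^3\pmod{n^3}$ implies $y\equiv z\pmod{n^3}$. By Cauchy's inequality, it is enough to bound the right hand side of \eqref{Jd2} when each $\calS_n$ itself has this property.

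For $k\in\mathbb Z$, the integral $\int_0^1e(\alpha k)W(n^3\alpha)\dd\alpha$ vanishes unless $n^3\mid k$, in which case it equals $\int_0^1e(\alpha k/n^3)W(\alpha)\dd\alpha$. Expanding the square in \eqref{Jd2}, we find that
\[
J_d=\int_0^1W(\alpha)\sum_{l\in\mathbb Z}\rho(l)e(\alpha l)\dd\alpha,
\]
where $\rho(l)$ counts the triples $(n,y,z)$ with
\[
M/d<n\le L/d,\qquad y,z\in\calS_n,\qquad n^3\mid y-z,\qquad y^3-z^3=ln^3.
\]
Plainly $\rho(0)\le d^{-2}YL$, and
\[
\sum_{l\ne0}\rho(l)\le\sum_{n>M/d}(Y/d)^2n^{-3}\ll Y^2M^{-2}.
\]
When $0<|l|\le P^3$, a triple counted by $\rho(l)$ satisfies $l=h(y^2+yz+z^2)$, where $h=(y-z)/n^3$ is an integer. There are $O(P^\eps)$ choices for the divisor $h$ of $l$. A positive integer $k$ has at most $6\tau(k)$ representations by the form $y^2+yz+z^2$, so there are then $O(P^\eps)$ choices for $y$ and $z$. These determine $n$. Hence $\rho(l)\ll P^\eps$, and
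\[
\sum_{l\ne0}\rho(l)^2\ll P^\eps Y^2M^{-2}.
\]
Now \eqref{Jd} follows from Schwarz's inequality and Parseval's identity.
\end{proof}

\section{A large value estimate}
Let $C=C(P,R)$ be the least number for which
\begin{equation}\label{Cdef}
\int_0^1|f(\alpha;Y,r)|^{2\sigma}\dd\alpha\le CY^\sigma\qquad(1\le Y\le P,\ 1\le r\le R).
\end{equation}
Trivially $1\le C\le P^\sigma$. We shall build the weight $W$ from the maximal sum
\[
f^*(\alpha;Q)=\max_{1\le Z\le Q}\,\max_{1\le r\le R}|f(\alpha;Z,r)|.
\]

\begin{lemma}\label{factor}
Suppose that $1\le M\le Y\le P$ and $1\le r\le R$, and put $Q=Y/M$. Then
\begin{equation}\label{fac}
|f(\alpha;Y,r)|\le M+\sum_{M<m\le MR}f^*(m^3\alpha;Q)
\end{equation}
and
\begin{equation}\label{max}
\int_0^1f^*(\alpha;Q)^{2\sigma}\dd\alpha\ll P^\eps RCQ^\sigma.
\end{equation}
\end{lemma}

\begin{proof}
Given $x\in\calA(Y,r)$ with $x>M$, multiply its prime factors together in non-increasing order until the product $m$ first exceeds $M$. If $p(m)$ denotes the least prime factor of $m$, then $x=my$, where
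\[
m\in\calA(Y,r),\qquad M<m\le Mp(m),\qquad y\in\calA(Y/m,p(m)).
\]
Conversely, every such pair $(m,y)$ arises from exactly one $x$. For fixed $m$ the sum over $y$ is $f(m^3\alpha;Y/m,p(m))$, and \eqref{fac} follows.

When $1\le Z\le Q$, orthogonality gives
\begin{align*}
|f(\alpha;Z,r)|&=\biggl|\int_{-1/2}^{1/2}f(\alpha+\theta;Q,r)\sum_{1\le l\le Z^3}e(-l\theta)\dd\theta\biggr|\\
&\le\int_{-1/2}^{1/2}|f(\alpha+\theta;Q,r)|\min\{Q^3,|\theta|^{-1}\}\dd\theta.
\end{align*}
The last expression does not depend on $Z$. By Minkowski's inequality and \eqref{Cdef}, its moment of order $2\sigma$ is $O(CQ^\sigma(\log 2Q)^{2\sigma})$. Summing over the integers $r\le R$ proves \eqref{max}.
\end{proof}

The next lemma is the heart of the proof. We apply it once with $g$ a smooth Weyl sum, and once with $g$ a classical Weyl sum.

\begin{lemma}\label{large}
Let $g$ and $g_D$ be as in \eqref{gdef}, and let $K\ge1$ and $1\le r\le R$. Suppose that $|f(\alpha;Y,r)|^2>KY$ for all $\alpha$ in a set $\calE\subseteq[0,1)$. Then
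\[
\int_\calE|g|^2\dd\alpha\ll P^\eps YK^{1-\sigma}\bigl(CR^{-1}+DR^{13}C^{1/2}\bigr)+P^\eps\int_\calE g_D^2\dd\alpha.
\]
\end{lemma}

\begin{proof}
We may suppose that $\calE$ is non-empty, so that $K<Y$. Define $M$ by the relation $M^\sigma=KR^{-8}$. By \eqref{sigma}, we have
\begin{equation}\label{M4}
M^{-4}=(R^8/K)^{\sigma-1}\le R^{13}K^{1-\sigma}.
\end{equation}
If $M<1$, the lemma follows from \eqref{M4} and the bound $\int_0^1|g|^2\dd\alpha\le Y$. Suppose then that $M\ge1$, and put
\[
Q=Y/M,\qquad\lambda=(KY)^{1/2},\qquad\nu=\lambda/(4MR).
\]
Since $MR^8\le K<\lambda<Y$, we have $M\le\lambda/4$ and $MR\le Y$. Define
\[
W(\alpha)=\begin{cases}2f^*(\alpha;Q)/\lambda,&\text{when $f^*(\alpha;Q)>\nu$},\\ 0,&\text{otherwise}.\end{cases}
\]
The terms of the sum in \eqref{fac} that do not exceed $\nu$ contribute at most $\lambda/4$ in total. Thus, for $\alpha\in\calE$,
\[
\lambda<|f(\alpha;Y,r)|\le\frac\lambda4+\frac\lambda4+\frac\lambda2\sum_{M<m\le MR}W(m^3\alpha),
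\]
and so \eqref{cover} holds with $L=MR$.

Write $\Delta=\int_0^1(f^*(\alpha;Q)/\nu)^{2\sigma}\dd\alpha$. Since $Q/\nu^2=16MR^2/K$ and $\sigma<3$, we see from \eqref{max} that
\begin{equation}\label{Delta}
\Delta\ll P^\eps CR^{1+2\sigma}M^\sigma K^{-\sigma}\le P^\eps CR^{-1}K^{1-\sigma}.
\end{equation}
Wherever $W\ne0$, one has $W=(2MR)^{-1}f^*/\nu$ and $f^*/\nu>1$. Hence
\[
\|W\|_1\le(MR)^{-1}\Delta\qquad\text{and}\qquad\|W\|_2\le M^{-1}\Delta^{1/2}.
\]
Lemma \ref{diff} now gives
\[
\int_\calE|g|^2\dd\alpha\ll P^\eps Y\bigl(\Delta+D(M^{-4}\Delta)^{1/2}\bigr)+P^\eps\int_\calE g_D^2\dd\alpha,
\]
and we finish by inserting \eqref{M4} and \eqref{Delta}.
\end{proof}

\section{New moment estimates, I: the moment of order $2\sigma$}
From now on we fix $\eta$ with $0<\eta\le1$ and take $R=P^\eta$. Smaller smoothness parameters are represented by $r$. Theorem \ref{thm3} follows from \eqref{Cdef} and the next lemma on choosing $\eta\le\eps/30$.

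\begin{lemma}\label{boot}
One has $C\ll R^{30}$.
\end{lemma}

\begin{proof}
Let $1\le Y\le P$ and $1\le r\le R$. Take $\calS=\calA(Y,r)$ and $D=R$, so that $g(\alpha)=f(\alpha;Y,r)$. For each power of two $K$ with $1\le K<Y$, apply Lemma \ref{large} to the set on which $KY<|g|^2\le2KY$. Multiply by $(KY)^{\sigma-1}$ and sum over $K$. The remaining points have $|g|^2\le Y$, and so
\begin{equation}\label{boot1}
\int_0^1|g|^{2\sigma}\dd\alpha\ll P^\eps Y^\sigma\bigl(CR^{-1}+R^{14}C^{1/2}\bigr)+P^\eps\int_0^1|g|^{2\sigma-2}g_R^2\dd\alpha.
\end{equation}
The part of the sum $g$ in which $d\mid x$ is $f(d^3\alpha;Y/d,r)$ when $d\in\calA(Y,r)$, and is otherwise empty. Thus \eqref{Cdef} gives
\[
\int_0^1g_R^{2\sigma}\dd\alpha\le\sum_{R\le d\le Y}C(Y/d)^\sigma\ll CY^\sigma R^{1-\sigma}.
\]
By H\"older's inequality and \eqref{Cdef}, the last integral in \eqref{boot1} is therefore
\[
\ll CY^\sigma R^{(1-\sigma)/\sigma}\le CY^\sigma R^{-1/2}.
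\]
We divide \eqref{boot1} by $Y^\sigma$, take the supremum over $Y$ and $r$, and put $\eps=\eta/4$. This yields
\[
C\ll CR^{-1/4}+R^{15}C^{1/2}.
\]
When $P$ is large in terms of $\eta$, the first term on the right may be absorbed on the left, and the lemma follows.
\end{proof}

\section{New moment estimates, II: the sixth moment}
We first put the classical estimates for $F$ in a convenient form.

\begin{lemma}\label{weyl}
There is a function $B\ge0$, with $\int_0^1B^6\dd\alpha\ll P^{3+\eps}$, such that
\[
F(d^3\alpha;P/d)\ll P^\eps(P/d)^{3/4}+B(\alpha)\qquad(d\in\mathbb N,\ \alpha\in\mathbb R).
\]
\end{lemma}

\begin{proof}
Let $Y\ge1$. By Dirichlet's theorem there are coprime integers $a$ and $q$ with $1\le q\le Y^2$ and $|q\alpha-a|\le Y^{-2}$. If $q>Y$, then Weyl's inequality \cite[Lemma 2.4]{Vau1997} gives
\[
F(\alpha;Y)\ll Y^{1+\eps}(q^{-1}+Y^{-1}+qY^{-3})^{1/4}\ll Y^{3/4+\eps}.
\]
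If $q\le Y$, we use the major arc bound (see \cite[Theorems 4.1, 4.2 and 7.3]{Vau1997})
\[
F(\alpha;Y)\ll Y(q+Y^3|q\alpha-a|)^{-1/3}+q^\eps(q+Y^3|q\alpha-a|)^{1/2},
\]
in which the second term is $O(Y^{1/2+\eps})$. In both cases $F(\alpha;Y)\ll Y^{3/4+\eps}+\Psi(\alpha;Y)$, where
\[
\Psi(\alpha;Y)=\max_{1\le q\le Y}\,\max_{a\in\mathbb Z}\,Y(q+Y^3|q\alpha-a|)^{-1/3}.
\]
Moreover,
\[
\int_0^1\Psi(\alpha;Y)^6\dd\alpha\le Y^6\sum_{q\le Y}\int_{-1/2}^{1/2}\frac{\dd\theta}{(q+Y^3|\theta|)^2}\ll Y^3\log(2Y).
\]
Since $\sum d^{-3}$ converges, we may take $B(\alpha)=\max_{1\le d\le P}\Psi(d^3\alpha;P/d)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $1\le r\le R=P^\eta$. Write $f=f(\alpha;P,r)$ and $F=F(\alpha;P)$, and put $I=\int_0^1|F^2f^4|\dd\alpha$. We divide the range of integration according to the size of $f$. By Parseval's identity, the points with $|f|^2\le P$ contribute at most $P^3$.

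Next let $K$ be a power of two with $1\le K\le P^{1/2}$, and let $\calE$ be the set on which $KP<|f|^2\le2KP$. By \eqref{Cdef} and Lemma \ref{boot}, this set has measure $O(R^{30}K^{-\sigma})$. We apply Lemma \ref{large} with
\[
Y=P,\qquad g=F,\qquad D=(P^{1/2}/K)^{2/5}.
\]
Lemma \ref{weyl} shows that
\[
g_D^2\ll P^\eps(P/D)^{3/2}+B^2=P^{1+\eps}KD+B^2.
\]
Using Lemma \ref{boot} again, we deduce that
\[
\int_\calE|F|^2\dd\alpha\ll P^{1+\eps}R^{30}DK^{1-\sigma}+P^\eps\int_\calE B^2\dd\alpha.
\]
On $\calE$ we have $|f|^4\asymp K^2P^2$. Also, since $3-\sigma>2/5$, we have $DK^{3-\sigma}\le P^{(3-\sigma)/2}=P^\delta$. Hence
\begin{equation}\label{piece}
\int_\calE|F^2f^4|\dd\alpha\ll P^{3+\delta+\eps}R^{30}+P^\eps\int_\calE B^2|f|^4\dd\alpha.
\end{equation}

Finally, let $\calE$ be the set on which $|f|^2>P^{3/2}$. Here Lemma \ref{boot} gives
\[
\int_\calE|f|^4\dd\alpha\le(P^{3/2})^{2-\sigma}\int_0^1|f|^{2\sigma}\dd\alpha\ll P^{3/2+\delta}R^{30}.
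\]
Lemma \ref{weyl} with $d=1$ gives $|F|^2\ll P^{3/2+\eps}+B^2$, so \eqref{piece} holds for this set too.

These $O(\log P)$ sets cover $[0,1)$. Adding their contributions and applying H\"older's inequality, we obtain
\[
I\ll P^{3+\delta+\eps}R^{30}+P^\eps\Bigl(\int_0^1B^6\dd\alpha\Bigr)^{1/3}\Bigl(\int_0^1|f|^6\dd\alpha\Bigr)^{2/3}.
\]
By orthogonality, both $\int_0^1|f|^6\dd\alpha$ and $I$ count solutions of the equation
\[
x_1^3+x_2^3+x_3^3=x_4^3+x_5^3+x_6^3,
\]
and every solution counted by the former is counted by the latter. Thus
\[
I\ll P^{3+\delta+\eps}R^{30}+P^{1+\eps}I^{2/3},
\]
whence $I\ll P^{3+\delta+30\eta+\eps}$. The theorem follows on taking $\eta$ small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Given $\eps>0$, choose $\eta$ as in Theorem \ref{thm2}, and put $P=(X/3)^{1/3}$. Let $t(n)$ count the representations $n=x^3+y^3+z^3$ with $1\le x\le P$ and $y,z\in\calA(P,P^\eta)$. One has $\operatorname{card}\calA(P,P^\eta)\gg P$ (see \cite[\S12.1]{Vau1997}). Hence, by Cauchy's inequality, orthogonality and Theorem \ref{thm2},
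\[
P^6\ll\Bigl(\sum_{n\le X}t(n)\Bigr)^2\le N(X)\sum_{n\le X}t(n)^2\ll N(X)P^{3+\delta+\eps}.
\]
Therefore $N(X)\gg X^{1-\delta/3-\eps}$, and $1-\delta/3=\beta$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CD2026} S. Chow and R. Dietmann, \emph{A linear bound in Waring's problem}, preprint (2026), arXiv:2611.29821.

\bibitem{Dav1939} H. Davenport, \emph{On Waring's problem for cubes}, Acta Math. \textbf{71} (1939), 123--143.

\bibitem{Dav1950} H. Davenport, \emph{Sums of three positive cubes}, J. London Math. Soc. \textbf{25} (1950), 339--343.

\bibitem{Dvd2026} M. Davidson, \emph{Linear bounds and restricted moments in Waring's problem}, preprint (2026), arXiv:2611.38306.

\bibitem{GMW2024} L. Guth, D. Maldague and H. Wang, \emph{Improved decoupling for the parabola}, J. Eur. Math. Soc. \textbf{26} (2024), 875--917.

\bibitem{Vau1985} R. C. Vaughan, \emph{Sums of three cubes}, Bull. London Math. Soc. \textbf{17} (1985), 17--20.

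\bibitem{Vau1986} R. C. Vaughan, \emph{On Waring's problem for cubes}, J. Reine Angew. Math. \textbf{365} (1986), 122--170.

\bibitem{Vau1989} R. C. Vaughan, \emph{A new iterative method in Waring's problem}, Acta Math. \textbf{162} (1989), 1--71.

\bibitem{Vau1997} R. C. Vaughan, \emph{The Hardy--Littlewood method}, 2nd edition, Cambridge University Press, Cambridge, 1997.

\bibitem{Woo1995} T. D. Wooley, \emph{Breaking classical convexity in Waring's problem: sums of cubes and quasi-diagonal behaviour}, Invent. Math. \textbf{122} (1995), 421--451.

\bibitem{Woo2000} T. D. Wooley, \emph{Sums of three cubes}, Mathematika \textbf{47} (2000), 53--61.

\bibitem{Woo2015} T. D. Wooley, \emph{Sums of three cubes, II}, Acta Arith. \textbf{170} (2015), 73--100; arXiv:1502.01944.

\end{thebibliography}
\end{document}
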